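\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RL}{\mathbb R}
\newcommand{\BBP}{\mathbb P}
\newcommand{\BBE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\Av}{\operatorname{Av}}

\title{A sharp entropic Elekes--R\'onyai inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Elekes--R\'onyai problem is the version of the sum-product problem that asks how much a single function of two variables must expand its inputs. We prove a sharp answer for entropy when one input is thin. Let $f$ be an analytic function that is not locally of the form $g(a(x)+b(y))$. Let $X,Y$ be independent random variables, neither of which concentrates near a point, and suppose the support of $Y$ has Assouad dimension at most $1/k$. Then the entropies at scale $2^{-N}$ satisfy
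\[
H_N(f(X,Y))\geq \Big(1-\frac1k\Big)H_N(X)+H_N(Y)-o(N).
\]
No regularity is required of $X$, and the coefficient is best possible for every $k$ and every $f$. We deduce a sharp lower bound for the differential entropy of $f(X,Y)$. We also deduce that $f$ maps any two Ahlfors regular sets of dimension $s\leq 1/k$ to a set of lower box dimension at least $(2-1/k)s$. Thus, for regular sets, the expansion exponent tends to the ideal value $2$ as the dimension tends to zero.
\end{abstract}

\section{Introduction}

\subsection{Entropy and the sum-product phenomenon}

A set of real numbers cannot be nearly closed under both addition and multiplication, unless it is very small or very large. Goh~\cite{Goh} proposed an entropy version of this principle. Li, Gavalakis and Kontoyiannis~\cite{LGK} showed that the exponent in Goh's conjecture cannot exceed $4/3$. After partial results in~\cite{GGK}, Li~\cite{Li} proved the conjecture with exponent $8/7$.

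Much of~\cite{LGK} concerns continuous random variables. Extending work of M\'ath\'e and O'Regan~\cite{MO}, it gives \emph{upper} bounds on the differential entropy of expressions that mix sums and products. The sum-product phenomenon is the assertion that such entropies are also \emph{large}. In the continuous setting this requires a non-concentration hypothesis, since addition and multiplication are almost indistinguishable on a very short interval. Under such a hypothesis, some gain is guaranteed by Bourgain's discretized ring theorem~\cite{Bou} and its descendants. The question is how large the gain really is.

\subsection{The Elekes--R\'onyai problem}

Elekes and R\'onyai~\cite{ER} found the natural form of this question for one function. If a real polynomial $f(x,y)$ is not a disguised sum or product, then $|f(A,B)|$ grows faster than $n$ for sets $A,B$ of size $n$. A basic example is $f(x,y)=x(x+y)$. Raz, Sharir and Solymosi~\cite{RSS} obtained the lower bound $n^{4/3}$, and Solymosi and Zahl~\cite{SZ} obtained $n^{3/2}$. The ideal exponent would be $2$, meaning that $f$ loses almost no information about its arguments. For the related sum-product problem, that exponent is now known to fail for finite sets of reals~\cite{BSSZ}.

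In the continuous setting, Raz and Zahl~\cite{RZ} proved that every analytic $f$ outside the same special class increases dimension by some positive amount. Explicit entropy gains for the pair $X+Y$, $f(X,Y)$ appear in~\cite{IPQSX}. For Ahlfors regular sets, Orponen~\cite{Orp} and Wu~\cite{Wu} proved very strong projection theorems, and sum-product estimates for such sets were derived by O'Regan~\cite{OR} and by Orponen and Shmerkin~\cite{OS}. We know of no earlier result in this setting that gives an Elekes--R\'onyai exponent above $3/2$.

\subsection{Outline of main results}

Write $H_N(X)$ for the entropy of the first $N$ binary digits of $X$.

\medskip\noindent
{\bf The entropic Elekes--R\'onyai inequality.}
Our main result is Theorem~\ref{thm:main}. Suppose that $f$ is not special, that $X,Y$ are independent and do not concentrate near a point, and that $Y$ is $t$-dimensional at most, at every location and scale. If $t\leq1/k$, the theorem says that
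\begin{equation}\label{eq:loss}
H_N(X)+H_N(Y)-H_N(f(X,Y))\leq \frac1k H_N(X)+o(N).
\end{equation}
In words, the information lost by applying $f$ is at most a fraction $1/k$ of the entropy of $X$. For $f(x,y)=x+y$, by contrast, almost all of that entropy can be lost.

\medskip\noindent
{\bf Consequences and optimality.}
In Section~\ref{s:cons} we show that, for $t=1/k$, equality can hold in~\eqref{eq:loss} for every $f$ and every value of $H_N(X)/N$. We also obtain the differential entropy bound $h(f(X,Y))\geq(1-1/k)h(X)-o(N)$, and the expansion exponent $2-1/k$ for regular sets. The thinness of $Y$ is essential to the argument, and we make no claim about arbitrary finite sets.

\medskip\noindent
{\bf A derivative principle for linear forms.}
The main tool is Theorem~\ref{thm:der}. If a linear form in a thin random vector depends smoothly on a random parameter, then the form essentially determines its own derivative with respect to that parameter. For a regular planar vector this is an entropy form of the theorems in~\cite{Orp,Wu}, and the idea of comparing nearby directions by an inverse theorem comes from those papers. The averaging over scales follows Hochman and Shmerkin~\cite{HS}.

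\medskip\noindent
{\bf The argument.}
At small scales $f(X,Y)$ looks like $U_0+\theta(X,Y)U_1$, where $U_0,U_1$ are the fine parts of $X,Y$. A projection theorem does not apply directly, because the laws of $U_0$ and $U_1$ depend in an arbitrary way on the same digits that determine the direction $\theta$. We eliminate $U_0$ by the Pl\"unnecke--Ruzsa inequality, at the price of introducing $k$ copies of $Y$. We then differentiate twice, first in $X$ and then in one copy of $Y$. The resulting mixed derivative is nonzero precisely when $f$ is not special. For regular sets, the case $k=2$ needs only the first differentiation and is accessible from~\cite{Orp}. The second differentiation is what allows $k$ to be arbitrary.

\section{Preliminaries}

\subsection{Entropy at a given scale}

Logarithms are to base $2$. For a bounded random vector $Z$ and an integer $r$, let $[Z]_r=\lfloor 2^rZ\rfloor$, taken coordinatewise, and let $H_r(Z)=H([Z]_r)$. We call $[Z]_r$ the level-$r$ cell of $Z$.

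If, given a $\sigma$-field $\cG$, the vector $2^rZ$ lies in a set of diameter $O(1)$, then $H_r(Z|\cG)=O(1)$. Hence $H_r(Z|\cG)$ changes by $O(1)$ when $Z$ is perturbed by $O(2^{-r})$, translated by a $\cG$-measurable vector, or multiplied by a $\cG$-measurable scalar that is bounded away from $0$ and $\infty$. We use these facts without comment.

The submodularity inequality for sums~\cite{KV} implies the entropic Pl\"unnecke--Ruzsa inequality. Applied to rounded variables, it says that for independent $Q,P_1,\ldots,P_q$,
\begin{equation}\label{eq:PR}
H_\ell\Big(Q+\sum_{u=1}^qP_u\Big)-H_\ell(Q)\leq\sum_{u=1}^q\big[H_\ell(Q+P_u)-H_\ell(Q)\big]+O(q).
\end{equation}

We write $\Av_r$ for the average over $r=0,\ldots,N-1$, and $o(1)$ for a term that tends to zero as $N\to\infty$ with the other parameters fixed. By telescoping,
\begin{equation}\label{eq:tel}
\Av_r H([Z]_{r+L}\,|\,[Z]_r,\cG)=\frac{L}{N}H_N(Z|\cG)+o(1).
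\end{equation}

\subsection{Thin and diffuse random variables}

A random vector $V$ is \emph{$(t,C)$-thin up to level $N$} if, whenever $0\leq r\leq r+m\leq N$, each value of $[V]_r$ is compatible with at most $C2^{tm}$ values of $[V]_{r+m}$. Here $C\geq1$. It is \emph{$(t,C)$-thin} if this holds for all $N$. A random variable supported on a set of Assouad dimension less than $t$ is $(t,C)$-thin for some $C$.

A \emph{modulus} is a nondecreasing positive function $\omega$ with $\omega(\delta)\to0$ as $\delta\to0$. We call $X$ \emph{$\omega$-diffuse up to level $N$} if $\BBP(X\in I)\leq\omega(|I|)$ for every interval $I$ of length at least $2^{-N}$. A sequence of random variables $\xi$, indexed by $N$, is \emph{diffuse} if
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{|I|=\delta}\BBP(\xi\in I)=0.
\]

Finally, $Y$ is \emph{Ahlfors $t$-regular} if $\BBP(|Y-y|\leq\delta)$ is comparable to $\delta^t$, uniformly over $y$ in its support and $0<\delta\leq1$. Such a $Y$ is thin and diffuse, and $H_N(Y)=tN+O(1)$. A set is Ahlfors $t$-regular if it is the support of such a variable.

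The first lemma makes a random variable thinner by revealing a proportional part of its entropy.

\begin{lemma}\label{lem:side}
Let $Y\in[0,1)$ be a $(t,C)$-thin random multiple of $2^{-N}$. Let $0<t'<t$ and let $b\geq1$ be an integer. There is a function $\Lambda$ of $Y$ such that $Y$ is $(t',4^b)$-thin conditionally on each value of $\Lambda$, and
\[
H(\Lambda)\leq(1-t'/t)H_N(Y)+O\big((N/b+1)\log(2b)\big),
\]
where the implied constant depends only on $C$.
\end{lemma}

\noindent{\sc Proof. }
For $0\leq j<N/b$, list the values of $[Y]_{(j+1)b}$ that are compatible with $[Y]_{jb}$ in order of decreasing probability. Let $i_j$ be the position of the actual value. The $i$th entry has conditional probability at most $1/i$, so
\[
\BBE\log i_j\leq H([Y]_{(j+1)b}\,|\,[Y]_{jb}).
\]
Also $i_j\leq\min\{2^b,C2^{tb}\}$. Put $p=\lfloor2^{t'b}\rfloor$, $\Lambda_j=\lceil i_j/p\rceil$ and $\Lambda=(\Lambda_j)_j$. Given $\Lambda$, a cell of level $jb$ has at most $p$ possible subcells of level $(j+1)b$, which gives the thinness. Moreover,
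\[
\log\Lambda_j\leq(\log i_j-t'b)_++2\leq(1-t'/t)\log i_j+\log C+2.
\]
Describing $\lfloor\log\Lambda_j\rfloor$ first shows that $H(\Lambda_j)\leq\BBE\log\Lambda_j+\log(b+1)$. Now sum over $j$.
\qed

\medskip
The second lemma pairs a diffuse variable with a copy that is close, but not too close.

\begin{lemma}\label{lem:pair}
Let $\xi\in[0,1]$ be a diffuse sequence, and let $n_0\geq1$ and $\eta>0$. There is an integer $n_1$ such that, for all large $N$, there is an exchangeable pair $(\xi,\tilde\xi)$ with
\[
\BBP\big(2^{-n_1}\leq|\xi-\tilde\xi|\leq2^{-n_0}\big)\geq1-\eta.
\]
\end{lemma}

\noindent{\sc Proof. }
Write $\xi=F^{-1}(u)$, where $F^{-1}$ is the quantile function and $u$ is uniform on $(0,1)$. Let $\tilde\xi=F^{-1}(\tilde u)$, where $\tilde u$ is obtained by flipping the $j$th binary digit of $u$. The pair is exchangeable. By monotonicity, $\BBE|\xi-\tilde\xi|\leq2^{1-j}$, so the upper bound holds with probability at least $1-\eta$ once $j$ is large. The closed interval with endpoints $\xi,\tilde\xi$ has mass at least $2^{-j}$ under the law of $\xi$. By diffuseness, its length is bounded below for all large $N$.
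\qed

\subsection{Special functions}

Let $f$ be real analytic on a connected neighborhood of $[0,1]^2$; any other compact square would do equally well. Where $f_xf_y\neq0$, define
\begin{equation}\label{eq:theta}
\theta=\frac{f_y}{f_x},\qquad \rho=\frac{\theta_x}{\theta},\qquad \kappa=\rho_y.
\end{equation}
We call $f$ \emph{special} if one of $f_x,f_y,\kappa$ vanishes identically. Up to normalization, $\kappa$ is the Blaschke curvature used in~\cite{RZ}. It vanishes identically exactly when $\theta$ is locally a product of a function of $x$ and a function of $y$, that is, when $f$ is locally of the form $g(a(x)+b(y))$. For $f=x(x+y)$ we have $\kappa=2/(2x+y)^2$, so this function is not special.

\section{An inverse inequality for sums}

If adding $P$ to $Q$ barely increases entropy, then $Q$ must be almost uniform at every scale where $P$ has entropy. This is Hochman's inverse theorem~\cite{Hoc}. We need it as a linear inequality, and we include a proof along his lines.

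\begin{lemma}\label{lem:inv}
For every $m\geq1$ there is an integer $q=q(m)$ with the following property. Let $Q\in[0,1)$ and $P\in[-C,C]$ be independent, let $0\leq d<1$, and let $\ell$ be a multiple of $m$. For $0\leq j<\ell/m$, put $h_j=H([Q]_{(j+1)m}\,|\,[Q]_{jm})$. Then
\[
(1-d)H_\ell(P)\leq q\big[H_\ell(Q+P)-H_\ell(Q)\big]+\sum_j(h_j-dm)_++O(\ell/m+q+m),
\]
where the implied constant depends only on $C$.
\end{lemma}

\noindent{\sc Proof. }
Let $S=Q+P_1+\cdots+P_q$, where the $P_u$ are independent copies of $P$. Conditioning on them shows that, for every $j$,
\begin{equation}\label{eq:base}
H([S]_{(j+1)m}\,|\,[S]_{jm})\geq h_j-2.
\end{equation}
Let $B$ be the set of $0\leq j\leq\ell/m-2$ with $H([P]_{(j+2)m}\,|\,[P]_{(j+1)m})\geq4$. We claim that, for suitable $q$,
\begin{equation}\label{eq:sat}
H([S]_{(j+1)m}\,|\,[S]_{jm})\geq m-O(1),\qquad j\in B.
\end{equation}

Fix $j\in B$ and put $i=(j+1)m$. Suppose $D,D'$ are i.i.d.\ on $2^m$ consecutive integers, and let $p=\BBP(|D-D'|\geq2)$. Some integer $z$ has $\BBP(|D-z|\geq2)\leq p$, so $H(D)\leq3+pm$. Apply this within each level-$i$ cell and average. It follows that two copies of $P$ that are conditionally independent given their common level-$i$ cell differ by at least $2^{-i-m}$ with probability at least $1/m$.

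Choosing one member of such a pair at random, we can write $P_u=c_u+\sigma_ud_u$. Here the $\sigma_u$ are fair signs independent of everything else, $0\leq d_u\leq2^{-i-1}$, and $\BBP(d_u\geq2^{-i-m-1})\geq1/m$. If $q$ is large enough in terms of $m$, then $\sum_ud_u^2\geq4^{m-i}$ with probability at least $1-1/m$. On this event, select a set of indices over which the sum of the $d_u^2$ lies in $[4^{m-i},2\cdot4^{m-i}]$, and condition on everything except the selected signs.

By the Berry--Esseen theorem, $S$ then lies in any given interval of length $2^{-i}$ with probability $O(2^{-m})$, so $H_i(S)\geq m-O(1)$. Its variance is $O(4^{m-i})$, so $H_{i-m}(S)=O(1)$. Since conditioning reduces entropy, \eqref{eq:sat} follows.

Summing~\eqref{eq:base} and~\eqref{eq:sat} gives
\begin{align*}
H_\ell(S)-H_\ell(Q)&\geq\sum_{j\in B}(m-h_j)-O(\ell/m)\\
&\geq(1-d)m|B|-\sum_j(h_j-dm)_+-O(\ell/m).
\end{align*}
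By the chain rule, $H_\ell(P)\leq m|B|+4\ell/m+m+O(1)$. Combining these two bounds with~\eqref{eq:PR} completes the proof.
\qed

\section{Entropy rates of linear forms}

\subsection{Definition and basic properties}

In this section all random variables depend on $N$, while dimensions and constants do not. The symbol $\lim_N$ denotes the limit along a fixed nonprincipal ultrafilter.

Let $V\in[0,1]^p$ be a random vector and let $\cG$ be a $\sigma$-field. A \emph{form} is a linear combination of the coordinates of $V$ with uniformly bounded, $\cG$-measurable coefficients. For a finite list $T$ of forms, let
\[
\varphi_T(L)=\lim_N\Av_rH([T]_{r+L}\,|\,[V]_r,\cG).
\]
The chain rule gives, for $n,\ell\geq0$,
\begin{equation}\label{eq:convex}
\varphi_T(n+\ell)-\varphi_T(n)=\lim_N\Av_RH([T]_{R+\ell}\,|\,[T]_R,[V]_{R-n},\cG).
\end{equation}
The right side is bounded and nondecreasing in $n$. Therefore the \emph{rate}
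\[
\Phi(T)=\lim_{L\to\infty}\varphi_T(L)/L
\]
exists, and~\eqref{eq:convex} increases to $\ell\Phi(T)$ as $n\to\infty$. Rates inherit the following properties from entropy.
\begin{itemize}
\item[(a)] Adding a form to a list cannot decrease the rate. It leaves the rate unchanged if the new form is a combination of the old ones with bounded $\cG$-measurable coefficients.
\item[(b)] If $\Phi(T_1,T_2)=\Phi(T_1)$, then $\Phi(T_1,T_2,T_3)=\Phi(T_1,T_3)$.
\item[(c)] If $T_1,T_2$ are conditionally independent given $([V]_r,\cG)$ for every $r$, then $\Phi(T_1,T_2)=\Phi(T_1)+\Phi(T_2)$.
\end{itemize}

\subsection{The derivative principle}

\begin{theorem}[Derivative principle]\label{thm:der}
Let $d<1$. Suppose that $\cG$ is generated by $(\xi,W)$, where:
\begin{itemize}
\item[(i)] conditionally on each value of $W$, the vector $V$ is $(d,C)$-thin;
\item[(ii)] $\xi$ is a diffuse sequence with values in an interval $I_0\subset[0,1]$, and it is independent of $(V,W)$.
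\end{itemize}
Let $a(\cdot,W):I_0\to\RL^p$ and its first two derivatives be bounded by $C$. Then the forms $T=a(\xi,W)\cdot V$ and $T'=\partial_\xi a(\xi,W)\cdot V$ satisfy
\[
\Phi(T,T')=\Phi(T).
\]
\end{theorem}

\noindent{\sc Proof. }
Implied constants depend only on $p,d,C$. Write $\varphi=\varphi_T$ and $\Phi=\Phi(T)$, and put
\[
\Delta(L)=L\Phi-\varphi(L)+\varphi(0),
\]
so that $\Delta(L)/L\to0$. Fix $m$, let $q=q(m)$ be as in Lemma~\ref{lem:inv}, and let $\ell$ be a multiple of $m$. Choose $n_0\geq\ell$ so large that
\[
\varphi(n_0)-\varphi(n_0-\ell)\geq\ell\Phi-\ell^{-2}.
\]
Apply Lemma~\ref{lem:pair} with $\eta=1/\ell$, taking $(\xi,\tilde\xi)$ independent of $(V,W)$. Let $G$ be the event in that lemma. On $G$, define the integer $n\in[n_0,n_1]$ and the number $g$ by
\[
\tilde\xi-\xi=2^{-n}g,\qquad \tfrac12<|g|\leq1.
\]
Both $G$ and $n$ are unchanged when $\xi$ and $\tilde\xi$ are swapped. Put $\tilde T=a(\tilde\xi,W)\cdot V$.

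From now on, entropies are computed for a fixed value of $(\xi,\tilde\xi,W)$, and $\BBE$ averages over that value. Define
\[
e(j,L)=\Av_RH([T]_{R+L}\,|\,[T]_R,[V]_{R-j}),
\]
and define $\tilde e(j,L)$ in the same way from $\tilde T$. These are nondecreasing in $j$. By~\eqref{eq:convex}, for any fixed $j$ and $L$,
\begin{align}
\lim_N\BBE\big[e(j,L)-e(0,L)\big]&\leq\Delta(L),\label{eq:stab1}\\
\lim_N\BBE\big[e(n_1,\ell)-e(n_0-\ell,\ell)\big]&\leq\ell^{-2}.\label{eq:stab2}
\end{align}
For a quantity $K$ depending on $R$, write $\langle K\rangle=\lim_N\BBE[1_G\Av_RK]$.

On $G$, and for each $R$, put $r=R-n$, $\cF=([V]_r,[T]_R)$, and
\[
Q=2^RT-[T]_R,\qquad P=g\,\partial_\xi a(\xi,W)\cdot\big(2^{-\ell}[V]_{r+\ell}-[V]_r\big).
\]
Then $Q\in[0,1)$ and $P=O(1)$.

\smallskip
\emph{Step 1: Adding $P$ to $Q$ does not increase entropy.}
Since $n\geq\ell$, Taylor's theorem gives
\[
2^R\tilde T=Q+P+c+O(2^{-\ell}),
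\]
where $c$ is $\cF$-measurable. In particular, $[\tilde T]_R$ takes $O(1)$ values given $\cF$. Hence
\[
\Av_RH_\ell(Q+P|\cF)\leq\tilde e(n,\ell)+O(1),\qquad \Av_RH_\ell(Q|\cF)=e(n,\ell).
\]
By exchangeability, $\BBE[1_G\tilde e(n,\ell)]=\BBE[1_Ge(n,\ell)]$. Thus
\begin{equation}\label{eq:step1}
\big\langle H_\ell(Q+P|\cF)-H_\ell(Q|\cF)\big\rangle\leq O(1).
\end{equation}

\emph{Step 2: $P$ and $Q$ are almost independent.}
Since $P$ is a function of $[V]_{r+\ell}$,
\[
\Av_RI([Q]_\ell;P\,|\,\cF)\leq e(n,\ell)-e(n-\ell,\ell)\leq e(n_1,\ell)-e(n_0-\ell,\ell).
\]
So $\langle I([Q]_\ell;P|\cF)\rangle\leq\ell^{-2}$ by~\eqref{eq:stab2}. Let $P^\circ$ have the same conditional law as $P$ given $\cF$, and be conditionally independent of $Q$.

Fix a value of $\cF$, and let $\iota$ be the corresponding mutual information. By Pinsker's inequality, the laws of $[Q]_\ell+[P]_\ell$ and $[Q]_\ell+[P^\circ]_\ell$ are within $\sqrt\iota$ in total variation. Each is supported on $O(2^\ell)$ points, so their entropies differ by $O(1+\ell\sqrt\iota)$. Jensen's inequality and~\eqref{eq:step1} now give
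\begin{equation}\label{eq:step2}
\big\langle H_\ell(Q+P^\circ|\cF)-H_\ell(Q|\cF)\big\rangle\leq O(1).
\end{equation}

\emph{Step 3: $P$ has small entropy.}
Apply Lemma~\ref{lem:inv} to $Q$ and $P^\circ$, conditionally on each value $z$ of $\cF$. With $i=R+jm$, the quantities in that lemma are
\[
h_j=H([T]_{i+m}\,|\,[T]_i,\cF=z).
\]
Let $h_j'\leq h_j$ be the same entropy conditioned also on $[V]_i$. By thinness, $h_j'\leq dm+O(1)$. Therefore
\[
(h_j-dm)_+\leq h_j-h_j'+O(1).
\]
The average of $h_j-h_j'$ over $z$ and $R$ is $e(n+jm,m)-e(0,m)+o(1)$, which is at most $e(n_1+\ell,m)-e(0,m)+o(1)$. So Lemma~\ref{lem:inv}, \eqref{eq:stab1} and~\eqref{eq:step2} give
\begin{equation}\label{eq:step3}
\big\langle H_\ell(P|\cF)\big\rangle\leq O\Big(\frac{\Delta(m)+1}{m}\,\ell+q+m\Big).
\end{equation}

\emph{Step 4: Conclusion.}
We have $H_\ell(P|\cF)=H([T']_{r+\ell}|\cF)+O(1)$. Also, $[T']_{r+\ell}$ takes $O(1)$ values given $[V]_{r+\ell}$. Hence
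\[
H([T']_{r+\ell}\,|\,[T]_{r+\ell},[V]_r)\leq H_\ell(P|\cF)+I([V]_{r+\ell};[T]_R\,|\,[T]_{r+\ell},[V]_r)+O(1).
\]
Put $\psi(L)=\Av_rH([T]_{r+L}|[V]_r)$. Up to $o(1)$, the average over $R$ of the mutual information above equals
\[
\big[\psi(n)-\psi(\ell)\big]-\big[\psi(n-\ell)-\psi(0)\big],
\]
which is $e(n-\ell,\ell)-e(0,\ell)+o(1)$. Since $n\leq n_1$, its contribution is at most $\Delta(\ell)$, by~\eqref{eq:stab1}.

The complement of $G$ has probability at most $1/\ell$, and on it we use the trivial bound $H([T']_{r+\ell}|[V]_r)\leq\ell+O(1)$. Together with~\eqref{eq:step3}, this gives
\[
\varphi_{(T,T')}(\ell)-\varphi_T(\ell)\leq O\Big(\frac{\Delta(m)+1}{m}\,\ell+q(m)+m\Big)+\Delta(\ell).
\]
Divide by $\ell$, let $\ell\to\infty$, and then let $m\to\infty$. We obtain $\Phi(T,T')\leq\Phi(T)$. The reverse inequality is property~(a).
\qed

\section{The entropic Elekes--R\'onyai inequality}

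\begin{theorem}\label{thm:main}
Let $f$ be analytic and not special. Let $k\geq1$ be an integer, let $0<t\leq1$, $C\geq1$ and $\varepsilon>0$, and let $\omega$ be a modulus. The following holds for all sufficiently large $N$.

Suppose $X,Y\in[0,1)$ are independent and $\omega$-diffuse up to level $N$, and $Y$ is $(t,C)$-thin up to level $N$. Then
\begin{equation}\label{eq:main}
H_N(f(X,Y))\geq\Big(1-\frac1k\Big)H_N(X)+\min\Big\{1,\frac1{kt}\Big\}H_N(Y)-\varepsilon N.
\end{equation}
\end{theorem}

The threshold for $N$ depends only on $f,k,t,C,\varepsilon$ and $\omega$. The variables may be discrete, continuous or singular.

\subsection{Reductions}

Suppose~\eqref{eq:main} fails for some pair $X,Y$ for each of infinitely many $N$, and take the ultrafilter to be supported on those $N$. Write $Z=f(X,Y)$ and $\lambda=\min\{1,1/(kt)\}$. To reach a contradiction, it suffices to prove that
\begin{equation}\label{eq:goal}
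\lim_N\frac1N\Big[H_N(Z)-\Big(1-\frac1k\Big)H_N(X)-\lambda H_N(Y)\Big]\geq0
\end{equation}
whenever $X,Y$ are independent diffuse sequences and $Y$ is $(t,C)$-thin up to level $N$. Replacing $Y$ by $2^{-N}[Y]_N$ changes the entropies by $O(1)$. So we may assume that $Y$ is a multiple of $2^{-N}$, and hence that it is $(t,C)$-thin.

Next we remove the degenerate points of $f$. The laws of $X,Y$ converge weakly along the ultrafilter to measures $\mu,\nu$, which have no atoms. The function $f_x^3f_y^3\kappa$ extends analytically to the whole square and is not identically zero. Its zero set contains only finitely many of the vertical segments $\{x\}\times[0,1]$, and it meets each of the others in a finite set. Hence this closed set is $(\mu\times\nu)$-null.

In a sufficiently fine dyadic grid, the squares whose closures meet the zero set therefore have arbitrarily small total mass. Condition on the grid square containing $(X,Y)$. This does not increase $H_N(Z)$, and it changes $H_N(X)$ and $H_N(Y)$ by $O(1)$. On each square of positive limiting mass it preserves independence, thinness and diffuseness. All the entropies are $O(N)$, so squares of small total mass contribute little to~\eqref{eq:goal}.

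We may thus assume that $(X,Y)$ lies in a fixed dyadic square on whose closure $f_x$, $f_y$ and $\kappa$ do not vanish. In particular, $|f_x|$, $|\theta|$ and $|\kappa|$ are bounded above and below there.

Fix $0<t'<\min\{t,1/k\}$ and an integer $b\geq1$, and let $\Lambda$ be given by Lemma~\ref{lem:side}. Let $M=\lfloor\sqrt N\rfloor$, and define
\[
\tau=\lim_N\frac1NH_N(Y\,|\,[Y]_M,\Lambda).
\]
By Lemma~\ref{lem:side},
\begin{equation}\label{eq:tau}
\tau\geq\frac{t'}{t}\lim_N\frac{H_N(Y)}N-O\Big(\frac{\log(2b)}b\Big).
\end{equation}

\subsection{General position}

Let $(Y^1,\Lambda^1),\ldots,(Y^k,\Lambda^k)$ be independent copies of $(Y,\Lambda)$, independent of $X$. Put $y^i=2^{-M}[Y^i]_M$. We use the rates of Section~4 with
\[
V=(Y^1,\ldots,Y^k),\qquad \cG=\sigma\big(X,(y^i,\Lambda^i)_{i\leq k}\big).
\]
By~\eqref{eq:tel}, $\Phi(Y^i)=\tau$ for each $i$. Recalling~\eqref{eq:theta}, let
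\[
\theta_i=\theta(X,y^i),\qquad\rho_i=\rho(X,y^i),\qquad T_j=\sum_{i\leq j}\theta_iY^i.
\]
The next lemma says that these sums lose no entropy. It is here that non-specialness is used.

\begin{lemma}\label{lem:gp}
For $1\leq j\leq k$, we have $\Phi(T_j)\geq j\tau$.
\end{lemma}

\noindent{\sc Proof. }
The case $j=1$ follows from property~(a). Let $j\geq2$.

First we differentiate in $X$. Apply Theorem~\ref{thm:der} with $\xi=X$ and $W=(y^i,\Lambda^i)_{i\leq k}$. Given $W$, the vector $V$ is $(kt',4^{bk})$-thin, and $kt'<1$. We obtain
\begin{equation}\label{eq:first}
\Phi(T_j,T_j')=\Phi(T_j),\qquad\text{where }T_j'=\sum_{i\leq j}\rho_i\theta_iY^i.
\end{equation}
Now eliminate $Y^j$ by forming
\[
S=T_j'-\rho_jT_j=\sum_{i<j}(\rho_i-\rho_j)\theta_iY^i.
\]
This is a form in $V^\circ=(Y^1,\ldots,Y^{j-1})$, and it depends on $y^j$ only through $\rho_j$.

Next we differentiate in $y^j$. Apply Theorem~\ref{thm:der} to $V^\circ$, with
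\[
\xi=y^j,\qquad W=\big(X,(y^i,\Lambda^i)_{i<j}\big).
\]
The sequence $\xi$ is diffuse and independent of $(V^\circ,W)$, and $V^\circ$ is conditionally thin with exponent $(j-1)t'<1$. The law of $V^\circ$ given $([V]_r,\cG)$ is its law given $([V^\circ]_r,\xi,W)$. So the rates in this application agree with those already defined.

The derivative of $S$ with respect to $y^j$ is $-\kappa(X,y^j)T_{j-1}$, and $|\kappa|$ is bounded below. Hence
\begin{equation}\label{eq:second}
\Phi(S,T_{j-1})=\Phi(S).
\end{equation}
By~\eqref{eq:first} and property~(a), $\Phi(T_j)=\Phi(T_j,S)$. By~\eqref{eq:second} and property~(b), this equals $\Phi(T_j,S,T_{j-1})$. Since $Y^j=(T_j-T_{j-1})/\theta_j$, properties~(a) and~(c) give
\[
\Phi(T_j)\geq\Phi(Y^j,T_{j-1})=\tau+\Phi(T_{j-1}).
\]
The result follows by induction.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $L$. Take $N$ so large that $M\geq L$, and let $M\leq r<N$. In the estimates below, the constants do not depend on $L$, $r$ or $N$. Put
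\[
x=2^{-r}[X]_r,\qquad U_0=2^rX-[X]_r,\qquad U_i=2^rY^i-[Y^i]_r,\qquad\vartheta_i=\theta(x,y^i).
\]
Let $\cC$ be generated by $[X]_r$ and $([Y^i]_r,\Lambda^i)_{i\leq k}$. The $\vartheta_i$ are $\cC$-measurable, and $U_0,U_1,\ldots,U_k$ are conditionally independent given $\cC$.

The $\sigma$-field generated by $([V]_r,\cG)$ contains $\cC$, and $\theta_i=\vartheta_i+O(2^{-r})$. Therefore
\begin{align}
H([T_k]_{r+L}\,|\,[V]_r,\cG)
&\leq H_L\Big(\sum_{i=1}^k\vartheta_iU_i\,\Big|\,\cC\Big)+O(1)\notag\\
&\leq H_L\Big(U_0+\sum_{i=1}^k\vartheta_iU_i\,\Big|\,\cC\Big)+O(1)\notag\\
&\leq kH_L(U_0+\vartheta_1U_1\,|\,\cC)-(k-1)H_L(U_0\,|\,\cC)+O(1).\label{eq:chain}
\end{align}
The last step is~\eqref{eq:PR}, together with the symmetry among the $k$ copies.

By independence, $H_L(U_0|\cC)=H([X]_{r+L}|[X]_r)$. Realize $Z$ as $f(X,Y^1)$. Taylor's theorem gives
\[
2^rZ=c+f_x\big(x,2^{-r}[Y^1]_r\big)\,(U_0+\vartheta_1U_1)+O(2^{-M}),
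\]
where $c$ is $\cC$-measurable. In particular, $[Z]_r$ takes $O(1)$ values given $\cC$. Since $|f_x|$ is bounded above and below,
\[
H_L(U_0+\vartheta_1U_1\,|\,\cC)=H([Z]_{r+L}\,|\,\cC)+O(1)\leq H([Z]_{r+L}\,|\,[Z]_r)+O(1).
\]

Substitute these into~\eqref{eq:chain} and average over $r$. The terms with $r<M$ are negligible, so~\eqref{eq:tel} yields
\[
\varphi_{T_k}(L)\leq L\lim_N\frac{kH_N(Z)-(k-1)H_N(X)}N+O(1).
\]
Divide by $L$ and let $L\to\infty$. By Lemma~\ref{lem:gp},
\[
\lim_N\frac1N\Big[H_N(Z)-\Big(1-\frac1k\Big)H_N(X)\Big]\geq\tau.
\]
Finally, use~\eqref{eq:tau}, let $b\to\infty$, and let $t'$ increase to $\min\{t,1/k\}$. Then $t'/t\to\lambda$, and we obtain~\eqref{eq:goal}.
\qed

\section{Consequences and optimality}\label{s:cons}

\subsection{Differential entropy}

A continuous random variable $X\in[0,1)$ has $h(X)\leq0$, and $-h(X)$ is its relative entropy from the uniform law. The first corollary says that a non-special operation with regular noise contracts this deficit.

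\begin{corollary}\label{cor:diff}
Let $f$ be analytic and not special, with $f_x\neq0$ on $[0,1]^2$. Let $Y\in[0,1)$ be Ahlfors $t$-regular, where $t\geq1/k$. Fix a modulus $\omega$ and $\varepsilon>0$. The following holds for all large $N$.

If $X\in[0,1)$ is independent of $Y$, is $\omega$-diffuse up to level $N$, and has a density that is constant on dyadic intervals of length $2^{-N}$, then
\[
h(f(X,Y))\geq\Big(1-\frac1k\Big)h(X)-\varepsilon N.
\]
\end{corollary}

\noindent{\sc Proof. }
Let $Z=f(X,Y)$. Given $([X]_N,Y)$, the density of $Z$ is $O(2^N)$, and $[Z]_N$ takes $O(1)$ values. Hence
\[
h(Z|[Z]_N)\geq h(Z|[Z]_N,[X]_N,Y)\geq-N-O(1).
\]
It follows that $h(Z)\geq H_N(Z)-N-O(1)$. Now apply Theorem~\ref{thm:main}, using $H_N(Y)=tN+O(1)$ and $H_N(X)=h(X)+N$.
\qed

\subsection{Near-quadratic expansion}

We write $\dim_H$, $\dim_A$ and $\underline{\dim}_B$ for Hausdorff, Assouad and lower box dimension.

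\begin{corollary}\label{cor:dim}
Let $f$ be analytic and not special, and let $A,B\subset[0,1]$ be Borel sets of positive Hausdorff dimension. For every integer $k\geq1$,
\[
\underline{\dim}_Bf(A,B)\geq\Big(1-\frac1k\Big)\dim_HA+\min\Big\{1,\frac1{k\dim_AB}\Big\}\dim_HB.
\]
In particular, if $A$ and $B$ are Ahlfors $s$-regular and $s\leq1/k$, then
\[
\underline{\dim}_Bf(A,B)\geq\Big(2-\frac1k\Big)s.
\]
\end{corollary}

\noindent{\sc Proof. }
Let $0<\alpha<\dim_HA$ and $0<\beta<\dim_HB$. Frostman's lemma gives independent $X\in A$ and $Y\in B$ with
\[
\BBP(X\in I)=O(|I|^\alpha),\qquad \BBP(Y\in I)=O(|I|^\beta)
\]
for all intervals $I$. Both variables are diffuse, and $H_N(X)\geq\alpha N-O(1)$ and $H_N(Y)\geq\beta N-O(1)$. Also, $Y$ is thin with any exponent $t>\dim_AB$, and trivially with $t=1$. The number of level-$N$ cells that meet $f(A,B)$ is at least $2^{H_N(f(X,Y))}$. Now apply Theorem~\ref{thm:main}.
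\qed

\medskip
Taking $k=\lfloor1/s\rfloor$, the lower bound for regular sets with $s<1$ is at least $2s-s^2/(1-s)$. The trivial upper bound is $2s$.

\subsection{Examples}

\begin{example}[Optimality]\label{ex:sharp}
Fix $0<t<1$ and $0<\alpha\leq1$. Let $Y$ have independent fair binary digits at the positions $i$ with $\lfloor ti\rfloor>\lfloor t(i-1)\rfloor$, and zeros elsewhere. Then $Y$ is Ahlfors $t$-regular.

Let $n=\lfloor(1-\alpha)N\rfloor$. Let $X$ be independent of $Y$, with independent fair digits at the positions that are perfect squares or exceed $n$, and zeros elsewhere. Then $X$ is $\omega$-diffuse for a modulus that does not depend on $N$, and $H_N(X)=\alpha N+O(\sqrt N)$.

For any Lipschitz $f$,
\begin{align*}
H_N(f(X,Y))&\leq H_n(X)+H_n(Y)+(N-n)+O(1)\\
&=(1-t)H_N(X)+H_N(Y)+O(\sqrt N).
\end{align*}
Taking $t=1/k$ with $k\geq2$, we see that~\eqref{eq:main} is asymptotically an equality, for every non-special $f$ and every $\alpha$. The density of $X$ is constant on dyadic intervals of length $2^{-N}$, and $h(Z)\leq H_N(Z)-N$ for every continuous $Z$. So the same example shows that Corollary~\ref{cor:diff} is sharp when $t=1/k$.

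If $Y$ is replaced by an independent copy of $X$, then $H_N(f(X,Y))\leq H_N(X)+O(\sqrt N)$. Thus some restriction on $Y$ beyond diffuseness is needed for any expansion at all. This also shows that the coefficient of $H_N(X)$ in~\eqref{eq:main} cannot be raised when $k=t=1$.
\end{example}

\begin{example}[Special functions]
Let $k\geq2$. Let $X,Y$ be i.i.d., with independent digits in base $2^{kb}$ that are uniform on $\{0,\ldots,2^b-1\}$. Both are Ahlfors $(1/k)$-regular, and
\[
H_N(X+Y)\leq(1+1/b)H_N(X)+O(1).
\]
For $b\geq3$, this violates~\eqref{eq:main} with $t=1/k$. Local changes of variable transfer the example to any function of the form $g(a(x)+b(y))$ with nonzero partial derivatives.
\end{example}

\noindent
{\bf Open problems.}
For $Y$ that is $(t,C)$-thin, Theorem~\ref{thm:main} and Example~\ref{ex:sharp} place the best coefficient of $H_N(X)$ in~\eqref{eq:loss} between $t$ and $1/\lfloor1/t\rfloor$. These agree when $1/t$ is an integer, and we do not know whether the answer is always $t$. Also, the extremal $X$ above is far from regular. When both $A$ and $B$ are Ahlfors $s$-regular, it remains possible that $f(A,B)$ always has the maximal dimension $\min\{2s,1\}$.

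\begin{thebibliography}{99}

\bibitem{BSSZ}
T.~F. Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov.
The sum-product conjecture is false for real numbers.
arXiv:2605.28781, 2026.

\bibitem{Bou}
J.~Bourgain.
On the Erd\H{o}s--Volkmann and Katz--Tao ring conjectures.
\emph{Geom. Funct. Anal.}, 13:334--365, 2003.

\bibitem{ER}
G.~Elekes and L.~R\'onyai.
A combinatorial problem on polynomials and rational functions.
\emph{J. Combin. Theory Ser. A}, 89:1--20, 2000.

\bibitem{GGK}
L.~Gavalakis, M.~K. Goh and I.~Kontoyiannis.
Entropy lower bounds and sum-product phenomena.
arXiv:2604.20233, 2026.

\bibitem{Goh}
M.~K. Goh.
On an entropic analogue of additive energy.
arXiv:2406.18798, 2024.

\bibitem{Hoc}
M.~Hochman.
On self-similar sets with overlaps and inverse theorems for entropy.
\emph{Ann. of Math.}, 180:773--822, 2014.

\bibitem{HS}
M.~Hochman and P.~Shmerkin.
Local entropy averages and projections of fractal measures.
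\emph{Ann. of Math.}, 175:1001--1059, 2012.

\bibitem{IPQSX}
A.~Iosevich, T.~Pham, N.~D. Quan, S.~Senger and B.~Xue.
Frostman random variables, entropy inequalities, and applications.
arXiv:2611.38057, 2026.

\bibitem{KV}
V.~A. Kaimanovich and A.~M. Vershik.
Random walks on discrete groups: boundary and entropy.
\emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{Li}
R.~Li.
The entropic sum-product phenomenon.
arXiv:2607.29042, 2026.

\bibitem{LGK}
R.~Li, L.~Gavalakis and I.~Kontoyiannis.
Entropic additive energy and entropy inequalities for sums and products.
arXiv:2506.20813, 2025.

\bibitem{MO}
A.~M\'ath\'e and W.~O'Regan.
Discretised sum-product theorems by Shannon-type inequalities.
arXiv:2306.02943, 2023.

\bibitem{OR}
W.~O'Regan.
Sum-product phenomena for Ahlfors-regular sets.
arXiv:2501.02131, 2025.

\bibitem{Orp}
T.~Orponen.
On the projections of Ahlfors regular sets in the plane.
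arXiv:2410.06872, 2024.

\bibitem{OS}
T.~Orponen and P.~Shmerkin.
Spread-out Furstenberg sets I: the sticky case.
arXiv:2610.13677, 2026.

\bibitem{RSS}
O.~E. Raz, M.~Sharir and J.~Solymosi.
Polynomials vanishing on grids: the Elekes--R\'onyai problem revisited.
\emph{Amer. J. Math.}, 138:1029--1065, 2016.

\bibitem{RZ}
O.~E. Raz and J.~Zahl.
On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes--R\'onyai theorem.
\emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem{SZ}
J.~Solymosi and J.~Zahl.
Improved Elekes--Szab\'o type estimates using proximity.
\emph{J. Combin. Theory Ser. A}, 201, 2024.

\bibitem{Wu}
M.~Wu.
Projection theorems with countably many exceptions and applications to the exact overlaps conjecture.
Preprint, 2025.

\end{thebibliography}

\end{document}
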